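\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\diam}{\operatorname{diam}}

\title[Stable directions in Novikov's problem]{Almost every direction is stable\\ in the generic Novikov problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the plane sections of the level surfaces of a $\Z^3$-periodic function $F:\R^3\to\R$. A direction $H$ is stable if the components of the sections orthogonal to $H$, at all levels, lie in strips determined by one integer vector, and this persists under perturbation. We prove that for a prevalent $F$, and for a Baire generic $F$, Lebesgue almost every direction is stable. In particular, the directions for which some level surface has a chaotic section form a null set. The same holds among even functions. This proves the measure zero part of Novikov's conjecture, with no restriction on the genus.
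\end{abstract}

\maketitle

\section{Introduction}

Let $F:\R^3\to\R$ be continuous and $\Z^3$-periodic and let $H\in\R^3\setminus\{0\}$. A {\it trajectory} of $(F,H)$ is a connected component of a set $\{F=c\}\cap\Pi_a$, where $\Pi_a=\{x\mid H\cdot x=a\}$. A nonsingular trajectory is {\it chaotic} if no strip of finite width in $\Pi_a$ contains it.

These curves are the semiclassical orbits of an electron in a metal with dispersion law $F$, placed in a uniform magnetic field $H$. Novikov \cite{N} posed the problem of describing them, and their behaviour at infinity governs the conductivity in strong fields (see \cite{MN,DL}). They are also the level lines of the quasiperiodic functions on the plane with three quasiperiods.

Zorich \cite{Z} proved that, in general position, the trajectories lie in strips when $H$ is close to a rational direction. Tsarev and Dynnikov found chaotic examples (see \cite{D1}). Dynnikov \cite{D1,D2} showed that a given direction can be chaotic at only one level, and that for generic $F$ a dense set of directions is covered by so-called stability zones. We use the following form of this notion. The direction $H$ is {\it stable} for $F$ if there exist $\ell\in\Z^3$, not parallel to $H$, and $D,\delta>0$ such that $\ell\cdot x$ varies by at most $D$ on every trajectory of $(F',H')$ whenever $\sup|F'-F|<\delta$ and $|H'-H|<\delta$. The directions that are not stable form a compact set $\mathscr{E}(F)\subseteq\R P^2$. It contains every direction that is chaotic at some level.

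Novikov conjectured that, for generic $F$, the chaotic directions of all levels taken together have measure zero, and even Hausdorff dimension less than two (see \cite{MN,DL}). Our main result proves the first assertion.

Let $G_1,G_2,\ldots$ be the real Fourier basis of $\T^3=\R^3/\Z^3$. Let $\varepsilon_j>0$ satisfy $\sum_j\varepsilon_j\Vert G_j\Vert_{C^r}<\infty$ for every $r$. Given $F_0\in C^\infty(\T^3)$, put
\begin{equation}\label{family}
F_\omega=F_0+\sum_{j\ge1}\omega_j\varepsilon_jG_j,\qquad \omega\in[-1,1]^{\mathbb N},
\end{equation}
where the $\omega_j$ are independent and uniformly distributed.

\begin{theorem}\label{main1}
For every $F_0\in C^\infty(\T^3)$ and almost every $\omega$, the set $\mathscr{E}(F_\omega)$ has measure zero. The same is true if $F_0$ is even and only the cosines are used in $(\ref{family})$.
\end{theorem}

So the conclusion is prevalent in the sense of \cite{HSY}. By the definition of stability, the measure of $\mathscr{E}(F)$ is upper semicontinuous in $F$ for the uniform topology. Theorem \ref{main1} makes it vanish on a dense set, which gives the following.

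\begin{corollary}\label{baire}
For $0\le r\le\infty$, the functions $F$ for which $\mathscr{E}(F)$ has measure zero form a dense $G_\delta$ subset of $C^r(\T^3)$. The same is true in the subspace of even functions.
\end{corollary}

The closest earlier results concern surfaces of genus three. De Leo and Dynnikov \cite{DD} proved that the chaotic directions of the skew polyhedron $\{4,6\,|\,4\}$ form a null set. Avila, Hubert and Skripchenko \cite{AHS} proved that this set has dimension less than two. A measure zero theorem for centrally symmetric surfaces of genus three has been announced by Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko (see \cite{PR}). The proofs in \cite{DD,AHS} rest on an explicit renormalization. Ours uses none, and it applies in every genus. It does not decide the question for an individual $F$, and it gives no bound on the dimension.

We treat discontinuities as free parameters, as Nogueira, Pires and Rosales \cite{NPR} did for piecewise contractions of the interval. In their setting, for almost every choice the backward orbits of the discontinuities are finite, and these orbits cut out an invariant partition which determines all the dynamics and survives perturbation. Here the discontinuities are the heights at which a plane section changes its topology. We also mention the related problem for interval translation maps, see \cite{DS} for the connection and \cite{DSS} for a topological genericity theorem.

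Section 2 treats a model whose discontinuities are free parameters. In Section 3 we reduce smooth functions to this model and prove the first part of Theorem \ref{main1}. Section 4 deals with even functions, and Section 5 discusses the limits of the result.

Unless stated otherwise, measure means Lebesgue measure and is denoted by $|\cdot|$. A vector $H$ is {\it totally irrational} if $H\cdot n\ne0$ for all $n\in\Z^3\setminus\{0\}$.

\section{Step colourings}

Let $Q$ be a positive multiple of $4$. Tile $\R^2$ by the squares of side $1/Q$ centred at the points $(i,j)/Q$, $i,j\in\Z$. A square is {\it black} if $i,j$ are both even, {\it white} if both are odd, and a {\it switch} otherwise. Once every switch is coloured black or white, the two colours are separated by disjoint simple {\it curves} made of edges of the tiling. Every vertex lies on exactly one curve, and every edge is a side of exactly one switch. This is the loop representation of bond percolation (see \cite{BKW}). A {\it component} is a connected component of the complement of the curves.

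Write $x=(y,x_3)$ and $n=(n',n_3)$ with $y,n'\in\R^2$. When $H_3>0$ we use $y$ and the {\it height} $a=H\cdot x$ as coordinates. Then $n\in\Z^3$ acts by $(y,a)\mapsto(y+n',a+H\cdot n)$. Distances in $\Pi_a$ are measured in the coordinate $y$.

A {\it step model} is given as follows. Choose signs $\sigma_1,\ldots,\sigma_k\in\{\pm1\}$, $k\ge2$, and switches $S_1,\ldots,S_k$, any two of which are either equal or inequivalent modulo $\Z^2$. A {\it flip} is a pair $f=(i,n)$ with $n\in\Z^3$. It has sign $\sigma_i$ and lies over $S_i+n'$. Its height, for the parameter $\lambda=(H,h)\in\R^3\times\R^k$, is the linear function
$$
f(\lambda)=h_i+H\cdot n .
$$
Fix a parameter with $H_3>0$ for which the flips over each switch have distinct heights and alternating signs. Let $\Omega$ be the open convex cone of all parameters with $H_3>0$ that give the same order over each switch. The open interval between two consecutive flips over a switch is a {\it segment}. The switch is black on the segment if the upper flip has sign $+1$, and white otherwise. The switches without flips receive fixed $\Z^2$-periodic colours.

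Thus each $\lambda\in\Omega$ defines a $\Z^3$-periodic colouring of $\R^3$. The plane $\Pi_a$ is {\it regular} if $a$ is not the height of a flip. Write $\lambda\le\lambda'$ if $H=H'$ and $\sigma_i(h_i'-h_i)\ge0$ for all $i$. In that case the black set of $\lambda'$ contains that of $\lambda$. Put $\sigma=(0,\sigma_1,\ldots,\sigma_k)\in\R^3\times\R^k$. We use the maximum norm on parameters. In this section $C$ denotes positive constants that depend only on the model.

Let $\Omega_+$ be the interior of the set of $\lambda$ for which the white components of all regular planes have uniformly bounded diameters. Define $\Omega_-$ in the same way with the black components. We call $\lambda$ {\it confined} if, in each regular plane, the components of one colour have bounded diameters. We call $\lambda$ {\it striped} if
\begin{itemize}
\item[(S1)] each regular plane has unbounded components of both colours;
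\item[(S2)] there exist $\ell\in\Z^3\setminus\{0\}$ and $D$ such that, for all parameters near $\lambda$, the function $\ell\cdot x$ varies by at most $D$ on every component of every regular plane.
\end{itemize}

\begin{theorem}\label{main2} In every step model the following holds.
\begin{itemize}
\item[(a)] Almost every $\lambda\in\Omega$ is confined or striped.
\item[(b)] Almost every line parallel to $\sigma$ that meets both $\Omega_+$ and $\Omega_-$ contains an interval of striped parameters.
\end{itemize}
\end{theorem}

Motion along the curves is a piecewise translation whose discontinuities are the flips. As in \cite{NPR}, the finite orbits issuing from the discontinuities will give an invariant partition. In \cite{NPR} finiteness comes from the ergodicity of an expanding left inverse. Nothing expands here, and we count rational parameters instead. Each of them carries a good partition, and a given partition persists on a convex set. The main point, Lemma \ref{box}, is that each rational parameter accounts for a definite volume of that set.

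A {\it loop} is a closed curve that occurs in some regular plane for some parameter, together with the list of the segments in use at the switches along it. We disregard closed curves that run only along switches without flips. The {\it lifetime} of a loop at $\lambda\in\Omega$ is the intersection of its segments. The loop is {\it present} if its lifetime is nonempty, and then its curve occurs throughout the lifetime. Presence means that all upper flips of its segments are higher than all lower ones, so it is an open convex condition.

Let $\Gamma(\lambda)$ be the set of $\Z^3$-orbits of loops present at $\lambda$. A present loop is determined by a flip that ends its lifetime and by one of two sides of the switch of that flip. Hence
\begin{equation}\label{few}
\#\Gamma(\lambda)\le 2k .
\end{equation}
A {\it cell} is a nonempty set $Z(\Gamma)=\{\lambda\in\Omega\mid\Gamma\subseteq\Gamma(\lambda)\}$. Cells are open convex cones.

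Let $M\subseteq\T^3$ be the boundary of the black set, with the boundary orientation. It is a closed surface and moves by an isotopy as $\lambda$ varies. Indeed, near the vertical line over a vertex it is a graph in the direction that leads from the black square to the white one. Each flip contributes a square of constant height, which is a simple saddle of the height function.

For $\lambda\in Z(\Gamma)$, cut $M$ along each loop of $\Gamma$ at one height of its lifetime. This divides $M$ into finitely many connected {\it pieces}, which are invariant under motion along the curves. Cap the boundary circles of a piece $\Sigma$ by the plane discs that they bound. We obtain a closed surface $\widehat\Sigma$ mapped to $\T^3$. Let $\Lambda_\Sigma\subseteq\Z^3$ be the image of $H_1(\widehat\Sigma)$. The {\it genus}, {\it rank} and {\it class} of $\Sigma$ are the genus of $\widehat\Sigma$, the rank of $\Lambda_\Sigma$ and the class of $\widehat\Sigma$ in $H_2(\T^3)$. They are constant on the cell. This way of cutting and capping is due to Zorich \cite{Z} and Dynnikov \cite{D1}, as are the arguments of the next two lemmas.

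We call $\Gamma$, and its cell, {\it trivial} if all pieces have rank at most one. All classes are then zero. We call it {\it integrable} if some piece has genus one and rank two.

\begin{lemma}\label{cells}
Let $\lambda=(H,h)$ with $H$ totally irrational. If $\lambda$ lies in a trivial cell, it is confined. If $\lambda$ lies in an integrable cell, it is striped.
\end{lemma}
\begin{proof}
Given a regular plane, slide the cuts within their lifetimes so that no cap lies in it. In the trivial case each lift of a piece to $\R^3$ stays within bounded distance of a rational line, which is transverse to the plane. So the curves have bounded diameters. The points enclosed by no curve form a single component, and all other components have bounded diameters.

In the integrable case let $\ell\ne0$ be an integer vector orthogonal to $\Lambda_\Sigma$, where $\Sigma$ has genus one and rank two. A lift of $\widehat\Sigma$ lies in a slab $|\ell\cdot x|\le D_0$, with $D_0$ locally uniform in $\lambda$. Every path across the slab has intersection number $\pm1$ with this lift. So no component crosses the slab or one of its translates, which gives (S2). A transversal to the corresponding strip in the plane meets the curves of the lift an odd number of times, and each closed one an even number of times. So one of these curves is infinite, which gives (S1).
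\end{proof}

A parameter $(p,h)\in\Omega$ is {\it rational} if $p\in\Z^3$ is primitive. The group $\Lambda_p=\{n\in\Z^3\mid p\cdot n=0\}$ acts on each plane as a sublattice of index $p_3$ in $\Z^2$. The quotient is a torus $\T_p$. A {\it tie} is a pair $i\ne j$ with $h_i-h_j\in\Z$. A flip is {\it simple} if it is the only flip in its connected component of the level set of the height $M\to\R/\Z$. A flip whose index belongs to no tie is simple.

\begin{lemma}\label{genus}
Let $\lambda$ be rational. A piece of $\Gamma(\lambda)$ with $m$ non-simple flips has genus at most $1+m/2$. In particular, if there are no ties, then $\Gamma(\lambda)$ is trivial or integrable.
\end{lemma}
\begin{proof}
A simple flip joins two disjoint curves of $\T_p$ into one, or splits one into two. If both of the two are essential, they are parallel. The class of the third is then divisible by two, hence zero. So one of the three curves lifts to a loop whose lifetime begins or ends at this flip. This gives a boundary circle of the piece, and different simple flips give different boundary circles. If the piece has genus $g$, $j$ flips and $b$ boundary circles, then $2-2g-b=-j$ and $b\ge j-m$.
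\end{proof}

Call $\Gamma$ {\it admissible} if $Z(\Gamma)\neq\emptyset$ and all pieces have class zero and rank at most two.

\begin{lemma}\label{winner}
Each admissible $\Gamma$ has an integer $W(\Gamma)$ with the following properties.
\begin{itemize}
\item[(i)] If $\Gamma\subseteq\Gamma'$ are admissible, then $W(\Gamma)=W(\Gamma')$.
\item[(ii)] If $\lambda\in\Omega_\pm$ is rational and has no ties, then $\Gamma(\lambda)$ is trivial, and $W(\Gamma(\lambda))$ equals $1$ on $\Omega_+$ and $0$ on $\Omega_-$.
\end{itemize}
\end{lemma}
\begin{proof}
The surface $\widehat\Sigma$ lifts to the noncompact manifold $\R^3/\Lambda_\Sigma$, whose second homology injects into that of $\T^3$. So the lift bounds a unique compact $3$-chain. Let $w_\Sigma$ be the multiplicity function of the projection of this chain to $\T^3$. The caps cancel in pairs, hence $1_{\rm black}-\sum_\Sigma w_\Sigma$ has no jumps. Let $W(\Gamma)$ be its value. This integer depends continuously on $\lambda$ and on the cuts, so it depends only on $\Gamma$.

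If $\Gamma\subseteq\Gamma'$, a piece $\Sigma$ of $\Gamma$ is a union of pieces of $\Gamma'$. Their chains, projected to $\R^3/\Lambda_\Sigma$, add up to a compact chain bounded by $\widehat\Sigma$. This proves (i).

In (ii) all curves are closed and have bounded diameters. So every piece is a pair of pants or a vertical tube without flips. On a plane containing no flip and no cap, $\sum w_\Sigma$ is the sum of the winding numbers of the curves. Evaluate it at a point enclosed by no curve. Such a point is black for $\lambda\in\Omega_+$ and white for $\lambda\in\Omega_-$.
\end{proof}

A rational parameter is {\it balanced} if the fractional parts of $h_1,\ldots,h_k$ are $\frac1{2k},\frac3{2k},\ldots,\frac{2k-1}{2k}$ in some order. A rational parameter without ties becomes balanced if we keep the integer parts and respace the fractional parts in their order. This moves it by less than $1$. It preserves the order of all flips, hence also $\Gamma(\lambda)$.

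We say that $\lambda$ is {\it marked} if it is balanced, $\Gamma(\lambda)$ is integrable, and there is $w\in\{0\}\times\R^k$ of norm at most $3$ such that $\lambda+w$ is balanced and $\Gamma(\lambda+w)$ is trivial.

\begin{lemma}\label{transition}
Suppose that two rational parameters with the same $p$ lie in trivial cells with different values of $W$. Then there is a marked parameter, with the same $p$, within distance $2$ of the line segment joining them.
\end{lemma}
\begin{proof}
Move the ends slightly so that they have no ties, and only finitely many points between them have a tie, one each. At the ends $\Gamma(\lambda)$ refines a trivial system, so it is trivial and has the same $W$. On each interval without ties, $\Gamma(\lambda)$ is constant, and it is trivial or integrable.

Suppose that it is trivial on all these intervals, and let $\mu$ be a point with a tie. Then $\Gamma(\mu)$ is contained in both neighbouring systems, so its pieces have class zero. By Lemma \ref{genus} they have genus at most two. For a piece of class zero, the cup product vanishes on the image of $H^1(\T^3;\R)$ in $H^1(\widehat\Sigma;\R)$. So its rank is at most its genus, and $\Gamma(\mu)$ is admissible. By Lemma \ref{winner}, $W$ does not change at $\mu$. This contradicts the hypothesis.

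Hence an integrable interval is adjacent to a trivial one. Take a point in each, close to their common end, and balance both.
\end{proof}

The next lemma adapts a basis of $\Z^3$ to the curves. The use of a minimal spanning tree to find homology generators that change little under local modifications is familiar from graph algorithms (see \cite{E}).

\begin{lemma}\label{tree}
Let $\lambda=(p,h)$ be balanced. There are a basis $u_0,u_1,u_2$ of $\Z^3$, with $p\cdot u_0=1$ and $u_1,u_2\in\Lambda_p$, and a function $\Phi(y,a)\in\Z^3$, defined for all vertices $y$ and heights $a$, with the following properties. Here $\Vert\cdot\Vert$ is the maximum norm in this basis.
\begin{itemize}
\item[(P1)] $\Phi(y+n',a+p\cdot n)=\Phi(y,a)+n$ for $n\in\Z^3$.
\item[(P2)] $\Vert\Phi(y,a)-\Phi(y',a')\Vert\le C(1+|a-a'|)$ if $y,y'$ are equal or adjacent.
\item[(P3)] Let $(p,h')\in\Omega$ be within distance $3$ of $\lambda$. Then $\Phi(\cdot,a)$ varies by at most $C$ along any arc of a curve of $(p,h')$ at height $a$ that projects injectively to $\T_p$. In particular this holds along every closed curve.
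\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathscr G$ be the graph formed by the edges of the tiling on $\T_p$. Choose $n\in\Z^3$ with $p\cdot n=1$, and let $\tau$ be the translation of $\T_p$ by $n'$. It generates the group of all integer translations of $\T_p$. So it permutes the edges of $\mathscr G$ in $2Q^2$ cycles. List the edges cycle by cycle, each cycle in its cyclic order. Now scan first the edges on the curves of $\lambda$ at height $0$, and then the other edges, both in the order of the list. Keep an edge unless it closes a cycle with those already kept. The result is a spanning tree $T$ that contains all but one edge of each curve at height $0$.

The tree $\tau T$ is obtained by the same rule from the curves at height $1$ and the translated list. The colourings at heights $0$ and $1$ differ in at most $k$ switches. So the two scanning orders differ by the displacement of at most $4k+2Q^2$ edges. Displacing an edge $e$ exchanges at most one edge of the tree, since both trees lie in the union of $e$ and the forest obtained by skipping $e$. Therefore
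\begin{equation}\label{swap}
\#(\tau T\setminus T)\le C .
\end{equation}

Let $\widetilde T$ be a lift of $T$ to $\R^2$. Define $\Phi(y,a)$ as the unique $n\in\Z^3$ such that $p\cdot n=\lfloor a\rfloor$ and $y\in\widetilde T+n'$. Then (P1) holds. The increment of $\Phi(\cdot,0)$ along an edge is the class in $H_1(\T_p)=\Lambda_p$ of the cycle that this edge forms with $T$. These classes generate $\Lambda_p$. When $T$ is contracted they become simple closed curves meeting at one point only, so their intersection numbers are $0$ or $\pm1$. Hence two of them form a basis $u_1,u_2$ of $\Lambda_p$, in which all of them have coordinates $0$ or $\pm1$.

The function $\Phi(\cdot,1)-\Phi(\cdot,0)$ descends to $\mathscr G$. It is constant along the edges of $\tau T\cap T$, and changes by one of the above classes along each other edge of $\tau T$. By (\ref{swap}), any two of its values differ by a vector with bounded coordinates in $u_1,u_2$. Let $u_0$ be one of these values. Now (P2) follows from (P1).

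In (P3) we may assume $0\le a<1$. The colouring of $\T_p$ in question differs from that of $\lambda$ at height $0$ in at most $C$ switches. So the arc consists of at most $C$ single edges and at most $C$ arcs of curves at height $0$. It therefore has at most $C$ edges outside $T$. Finally, a closed curve projects injectively because it is disjoint from its translates under $\Lambda_p$.
\end{proof}

\begin{lemma}\label{box}
There is $0<\epsilon<\frac1{10k}$, depending only on the model, with the following property. For every balanced $\lambda=(p,h)$ there is an open parallelepiped $V_\lambda\subseteq\R^{k+3}$, centred at $0$, such that
\begin{itemize}
\item[(i)] $|V_\lambda|=(2\epsilon)^{k+3}$, and the translates of $V_\lambda$ by $\Z^3\times\frac1k\Z^k$ are pairwise disjoint;
\item[(ii)] every vector of $V_\lambda$ is within $C\diam\T_p$ of some $t\lambda$ with $|t|<\epsilon$;
\item[(iii)] $\lambda'+V_\lambda\subseteq Z(\Gamma(\lambda'))$ for every balanced $\lambda'=(p,h')$ within distance $3$ of $\lambda$.
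\end{itemize}
\end{lemma}
\begin{proof}
Let $p,q_1,q_2$ be the basis dual to $u_0,u_1,u_2$, and let $e_3=(0,0,1)$. For $j=1,2$ put
$$
\theta_j=\frac{q_j\cdot e_3}{p_3},\qquad \xi_j=q_j-\theta_jp,\qquad \varphi_j(y,a)=q_j\cdot\Phi(y,a)-\theta_ja .
$$
Since $\Phi(y,a+p_3)=\Phi(y,a)+e_3$, (P2) gives $|\theta_j|\le C$. So $\varphi_j$ satisfies the bounds of (P2) and (P3). Translation by $n$ adds $\xi_j\cdot n$ to $\varphi_j$. Let $y_i$ be a corner of $S_i$ and define
$$
b_j=\Big(\xi_j,\ \big(\varphi_j(y_i,h_i)-\varphi_j(y_1,h_1)\big)_{1\le i\le k}\Big),
$$
$$
V_\lambda=\big\{t_0\lambda+t_1b_1+t_2b_2+(0,s)\ \big|\ |t_j|<\epsilon,\ s\in(-\epsilon,\epsilon)^k\big\}.
$$
The volume is as stated because $\det(p,\xi_1,\xi_2)=\pm1$. Suppose that a vector of $2V_\lambda$ lies in $\Z^3\times\frac1k\Z^k$. Its coordinates in the basis $p,q_1,q_2$ show that $t_1=t_2=0$, and then that $t_0=0$. Hence $s=0$ too. This proves (i).

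The third coordinate of $\xi_j$ is zero. By (P2), $|\xi_j\cdot n|\le C|n'|$ for $n\in\Lambda_p$, so $|\xi_j|\le C$. The function $\varphi_j(y,a)-\xi_j\cdot(y,0)$ is $\Z^3$-invariant. It changes by at most $C$ along an edge, and along a unit interval of heights. So its oscillation is at most $C\diam\T_p$. This bounds $b_j$ and proves (ii).

For a flip $f=(i,n)$ we have
\begin{equation}\label{shift}
f(b_j)=\varphi_j\big(y_i+n',f(\lambda)\big)-\varphi_j(y_1,h_1).
\end{equation}
Take a loop present at $\lambda'$, and let $a$ be the midpoint of its lifetime. Let $f$ be an end of one of its segments and put $d_f=|f(\lambda')-a|$. Then $d_f\ge\frac1{2k}$ and $|f(\lambda)-a|\le d_f+3$. Let $v\in V_\lambda$. By (\ref{shift}), (P2) and (P3), there is a number $a_v$, the same for all such $f$, with
$$
|f(v)-a_v|\le C\epsilon(1+d_f)<d_f,
$$
provided $\epsilon$ is small. So at $\lambda'+v$ all the upper flips are above $a+a_v$ and all the lower flips are below it. The same estimate for a single segment shows that $\lambda'+v\in\Omega$. Hence the loop is present at $\lambda'+v$, which proves (iii).
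\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
We begin with (b). Let $\pi$ be the projection of $\R^{k+3}$ onto the space $\R^{k+3}/\R\sigma$ of lines parallel to $\sigma$. Let $O$ be the set of lines that meet both $\Omega_+$ and $\Omega_-$, and let $Y$ be the set of lines that meet an integrable cell. Both are open cones. By Lemma \ref{cells} it suffices to prove that $O\setminus Y$ is null. For a ball $B$ in $O\cap\{H_3=1\}$ put $\widehat B=\{tz\mid z\in B,\ 1<t<8\}$, a convex set. By the Lebesgue density theorem it suffices to prove that
\begin{equation}\label{density}
|Y\cap\widehat B|\ge|\widehat B|/C\quad\textrm{for every such ball }B.
\end{equation}

\noindent Claim A. For large $R$ there are at least $|R\widehat B|/C$ marked parameters $\lambda$ with $\pi(\lambda+V_\lambda)\subseteq R\widehat B$.

Let $\rho$ be large in terms of $B$. Consider the lines $z=\pi(p,m)$, with $(p,m)\in\Z^{k+3}$, such that $p$ is primitive, $3R<p_3<4R$, $z/p_3$ lies in the ball concentric with $B$ of one third the radius, and $\Lambda_p$ has no nonzero vector shorter than $\rho$. The last condition excludes only finitely many hyperplanes. Primitive vectors have density $1/\zeta(3)$, so for large $R$ there are at least $|R\widehat B|/C$ such lines.

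By Lemmas \ref{winner} and \ref{transition}, each of these lines passes within distance $3$ of a marked parameter with the same $p$. Each marked parameter arises from at most $C$ lines. Minkowski's second theorem gives $\diam\T_p\le CR/\rho$. So the inclusion follows from Lemma \ref{box}(ii).\\

For $\Gamma$ integrable, $\Gamma'$ trivial and $w\in\{0\}\times\frac1k\Z^k$ of norm at most $3$, define the convex set
$$
K(\Gamma,\Gamma',w)=\{\lambda\in Z(\Gamma)\mid\lambda+w\in Z(\Gamma'),\ \pi(\lambda)\in R\widehat B\}.
$$
Let $K$ be the union of these sets.\\

\noindent Claim B. $|K|\ge|R\widehat B|/C$.

Assign each marked $\lambda$ of Claim A to one triple $(\Gamma(\lambda),\Gamma(\lambda+w),w)$ given by the definition of a marked parameter. By Lemma \ref{box}(iii), the corresponding set contains $\lambda+V_\lambda$. Let $\lambda_1,\ldots,\lambda_N$ be the parameters assigned to a given triple. By convexity, $K(\Gamma,\Gamma',w)$ contains the sets
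$$
\tfrac12\big(\lambda_i+\lambda_1+V_{\lambda_1}\big),\qquad 1\le i\le N .
$$
They are disjoint by Lemma \ref{box}(i), so $|K(\Gamma,\Gamma',w)|\ge N\epsilon^{k+3}$. By (\ref{few}), a point belongs to at most $C$ of the sets $K(\Gamma,\Gamma',w)$. Summing over the triples proves Claim B.\\

\noindent Claim C. A line $\{\lambda+t\sigma\}$ with $H$ totally irrational meets $K$ in a set of values of $t$ of measure at most $6$.

Otherwise there are three points $\lambda_1\le\lambda_2\le\lambda_3$ of $K$ on the line, at mutual distances greater than $3$. Avoiding countably many values of $t$, we may assume that $\Pi_0$ is regular for $\lambda_1$, $\lambda_3$ and $\lambda_2+w$, where $w$ is the vector that puts $\lambda_2+w$ in a trivial cell. We have $\lambda_1\le\lambda_2+w\le\lambda_3$. By Lemma \ref{cells}, $\lambda_1$ has an unbounded black component in $\Pi_0$ and $\lambda_3$ has an unbounded white one. So $\lambda_2+w$ has both. But $\lambda_2+w$ is confined, a contradiction.\\

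Claims B and C give $|\pi(K)|\ge|R\widehat B|/C$. Since $\pi(K)\subseteq Y\cap R\widehat B$ and $Y$ is a cone, (\ref{density}) follows. This proves (b).

For (a), let $B$ be a ball in $\Omega\cap\{H_3=1\}$. The count of Claim A gives at least $|R\widehat B|/C$ balanced parameters with $\lambda+V_\lambda\subseteq R\widehat B$. For each of them $\Gamma(\lambda)$ is trivial or integrable, by Lemma \ref{genus}. Apply the argument of Claim B to the convex sets $Z(\Gamma)\cap R\widehat B$. It shows that the trivial and integrable cells cover a proportion $1/C$ of $\widehat B$. Hence they cover almost all of $\Omega$, and Lemma \ref{cells} gives (a).
\end{proof}

\section{Stable directions}

We return to a smooth periodic $F$ and normalize $H=(\alpha,1)$, $\alpha\in\R^2$. Let $c_-(F,H)$ be the supremum of the $c$ for which the connected components of the sets $\{F\le c\}\cap\Pi_a$, $a\in\R$, have uniformly bounded diameters. Put $c_+(F,H)=-c_-(-F,H)$.

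If $c<c_-$, no component of $\{F\le c\}\cap\Pi_a$ crosses a sufficiently wide round annulus. Hence every such annulus contains a closed path in $\{F>c\}$ that winds around it. In particular $c_-\le c_+$. The functions $c_\pm$ are nondecreasing in $F$ and commute with the addition of constants, so they are $1$-Lipschitz for the uniform norm. Taking Hausdorff limits of continua of bounded size shows that $c_-$ is lower semicontinuous in $(F,H)$.

We write $\nabla_HF$ and $D_H^2F$ for the gradient and the Hessian along the planes $\Pi_a$. A {\it tangency} of $(F,c,H)$ is a point where $F=c$ and $\nabla_HF=0$. The triple is {\it nondegenerate} if $\{F=c\}$ is nonempty and, at every tangency, $\nabla F\ne0$ and $\det D^2_HF\ne0$. There are then finitely many tangencies modulo $\Z^3$. They are saddles or extrema of $F|_{\Pi_a}$ and move smoothly with the triple.

The next lemma turns the heights of the saddles into the discontinuities of a step model.

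\begin{lemma}\label{model}
Every nondegenerate triple has a neighbourhood $\mathscr U$ in $C^\infty(\T^3)\times\R\times\R^2$, a step model and an open ball $\mathscr T\subseteq\R^{k-m}$ with the following property. Let $(F,c,H)\in\mathscr U$ and $\tau\in\mathscr T$. Let $s_1,\ldots,s_m$ be suitable continuous lifts of the saddle tangencies. Then
$$
\lambda(F,c,H,\tau)=(H,\ H\cdot s_1,\ldots,H\cdot s_m,\ \tau)\in\Omega .
$$
For this parameter, every path of diameter at least $1$ in $\{F>c\}\cap\Pi_a$, with $\Pi_a$ regular, can be turned into a black path by moving its points at most $1$. Closed paths remain closed. The same holds for $\{F<c\}$ and white paths.
\end{lemma}
\begin{proof}
Put $g_a(y)=F(y,a-\alpha\cdot y)-c$, and let $g_a^0$ be this function for the given triple. Surround the tangencies periodically by disjoint boxes $U\times I$ on which $\partial_ag^0_a\ne0$. Here $U$ is a closed disc of diameter less than $\frac1{10}$ and $I$ is an interval of heights, both centred at the tangency. At a saddle, let $A^+$ and $A^-$ be the diameters of $U$ along the positive and negative eigendirections. Let $v(a)$ be the critical value of $g_a$ in $U$. It is monotone and vanishes at the height of the tangency.

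Choose $U$, then $I$, then $\kappa>0$ small. For all triples near the given one we then have the following, together with the corresponding statements for $-g_a$ and $A^-$.
\begin{itemize}
\item[(1)] At an extremum, $U\cap\{g_a>2\kappa\}$ is connected or empty for $a\in I$.
\item[(2)] At a saddle, for $a\in I$, both ends of $A^+$ lie in $U\cap\{g_a>2\kappa\}$ and every component of this set contains one of them. The two ends are joined in $U\cap\{g_a>0\}$ only if $v(a)>0$.
\item[(3)] For every $a$, the gradient flow of $g_a$, run for a fixed short time, moves points by less than $\frac1{10}$. It sends $\{g_a>0\}$ into the union of $\{g_a>2\kappa\}$ and the interiors of the discs $U$ with $a\in I$.
\end{itemize}
Statement (3) holds because $|\nabla g_a|$ is bounded below near $\{g_a=0\}$ away from the tangencies.

For large $Q$ we require a switch to be black at height $a$ if $g^0_a\ge\kappa$ somewhere on it, and white if $g_a^0\le-\kappa$ somewhere on it. These requirements concern disjoint closed sets of heights. So they can be met with finitely many flips modulo $\Z^3$, and we add two superfluous flips if there are none.

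We use the remaining freedom near each saddle $s_i$. Join the ends of $A^+$ by a chain of black squares and switches close to $A^+$. Join the ends of $A^-$ by a chain of white squares and switches close to $A^-$. Choose the chains so that they share exactly one switch $S_i$. At the height of $s_i$ we have $\pm g_a^0\ge0$ on $A^\pm$. Hence, for $a$ in a neighbourhood of $I$, we may keep the other switches of the first chain black where $v(a)\ge0$ and slightly beyond. Likewise we keep the other switches of the second chain white where $v(a)\le0$ and slightly beyond. We let $S_i$ flip at the height $h_i=H\cdot s_i$, black on the side $v>0$.

Let $\tau$ denote the heights of all other flips. If $\mathscr U$ and $\mathscr T$ are small, every switch within $2/Q$ of $\{g_a>2\kappa\}$ is black, and the first chain is black whenever $a\in I$ and $v(a)>0$.

Take a path in $\{g_a>0\}$ and apply (3). The new path splits into finitely many arcs, each in $\{g_a>2\kappa\}$ or in a disc $U$, with division points in $\{g_a>2\kappa\}$. Shrink an initial or final arc in a disc to its division point. By (1) and (2), each other arc in a disc can be replaced by one that runs in $U\cap\{g_a>2\kappa\}$ and, only if $v(a)>0$, along the first chain. Finally go around the white squares met by the path. White paths are treated in the same way.
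\end{proof}

Moving $(F,c)$ in the direction $(G,\dot c)$ moves $H\cdot s_i$ at the rate $(\dot c-G(s_i))/\partial_3F(s_i)$. Trigonometric polynomials take arbitrary values at finitely many points of $\T^3$. So, for fixed $H$ and $N$ large, the map
\begin{equation}\label{subm}
(\omega_1,\ldots,\omega_N,\tau)\mapsto h(F_\omega,c,H,\tau)\in\R^k
\end{equation}
is a submersion near the given triple.

\begin{lemma}\label{nondeg}
Let $H$ be totally irrational. For almost every $\omega$, the triple $(F_\omega,c,H)$ is nondegenerate for all but countably many values $c$ of $F_\omega$. Moreover, if $c_-=c_+$, it is nondegenerate for $c=c_\pm$.
\end{lemma}
\begin{proof}
Let $\mathscr P$ be the space of trigonometric polynomials of degree at most two in each variable. By Fubini's theorem we may consider $F=F_1+P$, with $F_1$ fixed and $P\in\mathscr P$. The elements of $\mathscr P$ have arbitrary $2$-jets at each point. So each of the conditions
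\begin{itemize}
\item[(I)] $\nabla_HF(x)=0$, $\nabla F(x)\neq0$ and $D^2_HF(x)$ has rank one,
\item[(II)] $\nabla F(x)=0$ and $D^2_HF(x)$ is nonsingular,
\end{itemize}
defines a manifold of pairs $(P,x)$ of dimension $\dim\mathscr P$. The other degeneracies have smaller dimension. By Sard's theorem, for almost every $P$ all degenerate tangencies lie on countably many smooth local sections $x(P)$ of these manifolds, with $D^2F(x)$ nonsingular in case (II). This proves the first assertion.

Put $v(P)=F(x(P))$ for one such section, and suppose that $c_-=c_+=v$ on a set of positive measure. At a density point of this set the Lipschitz functions $c_\pm$ are differentiable, with derivative $dv$. We fix such a point and put $c=v(P)$.

In case (I), let $e$ span the kernel of $D^2_HF(x)$. Then $D^2F(x)e=\beta H$ and $\nabla F(x)=\beta'H$ with $\beta'\ne0$. Differentiating $\partial_eF(x(P))=0$ in the direction $G$ gives $\partial_eG(x)+\beta H\cdot\dot x=0$. Hence $\beta\ne0$ and
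$$
dv(G)=G(x)-(\beta'/\beta)\,\partial_eG(x).
$$
Take $G=(1+tL)^2$, where $L$ has degree one, $L(x)=0$ and $\partial_eL(x)=1$. For a suitable $t$ we get $G\ge0$ and $dv(G)<0$. This contradicts the monotonicity of $c_-$.

In case (II), $dv(G)=G(x)$. The zeros of $\nabla_HF$ near $x$ form a curve on which $F$ has a strict local extremum at $x$. Replacing $F$ by $-F$, we assume it is a minimum. Let $B$ be a small closed ball centred at $x$ such that $F>c$ at all other zeros of $\nabla_HF$ in $B$. Let $B'$ be the concentric ball of half the radius. Let $\chi\ge0$ be smooth, equal to $1$ on $B$, and supported in a slightly larger ball. There are $\eta_1,\delta>0$ such that $F$ drops by at least $\delta$ along any orbit of $-\chi\nabla_HF$ in $\{F\le c+\eta_1\}$ that passes from $\partial B$ to $B'$.

Put $d(z)=\sum_j\sin^2\pi z_j$ and $G(z)=\gamma-d(z-x)$, with $\gamma>0$ so small that $G<0$ outside $B'+\Z^3$. Since $dv(G)>0$, we can fix $0<t<\delta/\gamma$ with $c_-(F+tG,H)>c$. So there are $0<\eta_2<\eta_1$ and $D$ such that the components of all the sets $\{F+tG\le c+\eta_2\}\cap\Pi_a$ have diameter at most $D$.

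Let $0<\eta<\eta_2$ and fix $a$. Call $B+n$ {\it bad} if $(B+n)\cap\Pi_a\cap\{F\le c+\eta\}$ contains a zero of $\nabla_HF$. The distance from the centre of a bad ball to $\Pi_a$ tends to $0$ with $\eta$. As $H$ is totally irrational, for small $\eta$ any two bad balls are more than $2D+4$ apart, for every $a$.

Take a path in $\{F<c+\eta\}\cap\Pi_a$ that avoids the bad balls. Apply to it the translates of the flow of $-\chi\nabla_HF$ at all the other balls, for a time so long that no point stays in one of these balls throughout. A point that ends in $B'+\Z^3$ has then lowered $F$ by at least $\delta$. So the new path lies in $\{F+tG\le c+\eta\}$, and the old one has diameter at most $D+1$. It follows that all paths in $\{F<c+\eta\}\cap\Pi_a$ have uniformly bounded diameters. Thus $c_->c$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main1}, first part}]
We consider only totally irrational $H$. Cover the set of $(\omega,c,H)$ with $(F_\omega,c,H)$ nondegenerate by countably many neighbourhoods as in Lemma \ref{model}. Choose them so small that (\ref{subm}) is a submersion on each, for some $N$. In the claims below, $(F,c,H)$ lies in one of them and $\lambda=\lambda(F,c,H,\tau)$.\\

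\noindent Claim D. If $\lambda$ is striped, then $H$ is stable for $F$.

Apply (S2) and Lemma \ref{model} at the levels $c\pm\delta$, with $\delta$ small and $H'$ near $H$. They bound the variation of $\ell\cdot x$ along paths in $\{F>c-\delta\}$ and in $\{F<c+\delta\}$ that lie in a regular plane orthogonal to $H'$. These sets are open, so the bound holds in every such plane. If $\sup|F'-F|<\delta$, each trajectory of $(F',H')$ lies in one of the two sets. Finally, $\ell$ is not parallel to $H$.\\

\noindent Claim E. For almost every $(\omega,H)$ with $c_-<c_+$, the direction $H$ is stable for $F_\omega$.

By Lemma \ref{nondeg}, Theorem \ref{main2}(a), the submersion (\ref{subm}) and Fubini's theorem, we can choose $c\in(c_-,c_+)$ and $\tau$ so that $\lambda$ is confined or striped. Suppose it is confined. Say the white components of a regular plane $\Pi_a$ have bounded diameters. By Lemma \ref{model}, so do the components of $\{F<c\}\cap\Pi_a$. The $\Z^3$-translates of $\Pi_a$ are dense. So for each $c'<c$ the components of $\{F\le c'\}$ have uniformly bounded diameters in all planes. This gives $c\le c_-$, which is false. Hence Claim D applies.\\

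For a given model, let $E_H$ be the set of $h$ with $(H,h)\in\Omega$ that lie in the closures of both $\{h'\mid(H,h')\in\Omega_+\}$ and $\{h'\mid(H,h')\in\Omega_-\}$.\\

\noindent Claim F. For almost every $H$, the $(k-1)$-dimensional Hausdorff measure of $E_H$ is zero.

Let $h\in E_H$ and $(H,h')\in\Omega$. By monotonicity, $(H,h')\in\Omega_+$ if all the numbers $\sigma_i(h_i'-h_i)$ are positive, and $(H,h')\in\Omega_-$ if all are negative. So the line through $(H,h)$ parallel to $\sigma$ meets $\Omega_+$ and $\Omega_-$ and contains no interval of striped parameters. By Theorem \ref{main2}(b), the projection of $E_H$ along $\sigma$ is null for almost every $H$.

The open sets $\Omega_+$ and $\Omega_-$ are disjoint. Hence, for $h,h'\in E_H$, the numbers $\sigma_i(h_i'-h_i)$ are neither all positive nor all negative. Their largest modulus is thus at most their maximum minus their minimum. So $E_H$ is a Lipschitz graph over its projection, which proves Claim F.\\

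\noindent Claim G. If $c_-=c_+=c$, then $h(F,c,H,\tau)\in E_H$ for every $\tau\in\mathscr T$.

Let $c'<c$ be close to $c$. By (\ref{subm}), every parameter near $\lambda(F,c',H,\tau)$ is a positive multiple of some $\lambda(F',c',H',\tau')$ with $(F',H')$ near $(F,H)$. By semicontinuity, $c'<c_-(F',H')$. So every sufficiently wide annulus contains a closed path in $\{F'>c'\}$ that winds around it. By Lemma \ref{model} the same is true of black paths, and the white components have uniformly bounded diameters. Thus $\lambda(F,c',H,\tau)\in\Omega_+$. In the same way $\lambda(F,c',H,\tau)\in\Omega_-$ for $c'>c$. Let $c'\to c$.\\

Fix $H$ as in Claim F for all our models, fix one neighbourhood, and fix $\omega_j$ for $j>N$. Since (\ref{subm}) is a submersion, the set of $(\omega_1,\ldots,\omega_N,\tau,c)$ with $h\in E_H$ is null for the Hausdorff measure of codimension one. So its image under the projection that forgets $c$ is Lebesgue null. By Claim G and Lemma \ref{nondeg}, $c_-<c_+$ for almost every $(\omega,H)$. Claim E and Fubini's theorem complete the proof.
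\end{proof}

\section{Even functions}

Call a step model {\it symmetric} if there is an involution $i\mapsto i^*$ with $S_{i^*}=-S_i$ and $\sigma_{i^*}=-\sigma_i$, the fixed colours are symmetric about $0$, and $\Omega$ meets the subspace
$$
\mathscr S=\{(H,h)\mid h_{i^*}=-h_i\ \textrm{for all}\ i\}.
$$
Note that $\sigma\in\mathscr S$. For $\lambda\in\mathscr S\cap\Omega$ the colouring is invariant under $\iota(x)=-x$. Since $4$ divides $Q$, the fixed points of $\iota$ in $\T^3$ lie over centres of black squares. So $\iota$ acts freely on $M$.

The new difficulty is that ties come in mirror pairs, and $W$ can change at such a pair.

\begin{lemma}\label{double}
Let $\mu\in\mathscr S$ be rational with exactly two ties, which are mirror images and occur at different heights modulo $1$. If a piece of $\Gamma(\mu)$ has class zero and rank three, then it contains two essential curves of $\T_p$ that are not parallel.
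\end{lemma}
\begin{proof}
The rank of such a piece $\Sigma$ is at most its genus. So equality holds in Lemma \ref{genus}, with $m=4$. This means that each tied pair of flips lies in one connected level set in $\Sigma$, and that the boundary circles correspond bijectively to the simple flips. Also $\iota\Sigma=\Sigma$.

Collapse each connected level set in $\Sigma$ to a point, and delete the edges that lead to boundary circles. We get a connected graph $X$ whose edges are families of essential curves. Simple flips give vertices of degree two. The two other vertices are exchanged by $\iota$. Their neighbourhoods in $\Sigma$ have Euler characteristic $-2$, so they are tori with two holes or spheres with four holes.

The involution $\iota$ acts freely on $X$. Indeed it fixes no flip, and it would reverse an invariant essential curve and so have a fixed point on it. Hence its $(-1)$-eigenspace in $H_1(X;\Q)$ has dimension $-\chi(X)/2$. Let $L\subseteq\Lambda_p\otimes\Q$ be spanned by the cycles in the neighbourhoods of the vertices. Then $H_1(X;\Q)$ maps equivariantly onto $\Q^3/L$, where $\iota$ acts as $-1$. Therefore
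$$
3\le\dim L-\chi(X)/2 .
$$
For tori $\chi(X)=0$, which is impossible. For spheres $\chi(X)=-2$, so $\dim L=2$. In this case $L$ is spanned by essential curves.
\end{proof}

\begin{lemma}\label{symm}
In a symmetric model, Theorem \ref{main2} holds for the parameters and the lines in $\mathscr S$.
\end{lemma}
\begin{proof}
Balancing preserves $\mathscr S$. For $\lambda'\in\mathscr S$, the convex set $Z(\Gamma(\lambda'))$ is invariant under the linear involution $(H,h_i)\mapsto(H,-h_{i^*})$. So in Lemma \ref{box} we may replace $b_j$ by its average with its mirror image, and take $(0,s)\in\mathscr S$. The lemma then holds within $\mathscr S$, with a fixed positive volume. This proves (a) as before. For (b) it remains to prove Claim A for arbitrarily large $R$.

Consider the lines counted in Claim A, now in $\mathscr S$, and repeat the proof of Lemma \ref{transition} for each. A generic path in $\mathscr S$ meets single ties $\{i,i^*\}$ and double ties as in Lemma \ref{double}. Either we find a marked parameter, or $W$ changes at a double tie between two trivial intervals. If the first alternative holds for half of the lines, we are done.

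In the second alternative some piece has rank three, and Lemma \ref{double} provides an essential curve $\gamma$, of primitive class $s\in\Lambda_p$. Its lifetime is defined as for loops, for all parameters with $H\cdot s=0$. It is nonempty on both sides of the double tie. So we obtain balanced $\lambda$ and $\lambda+w$ near the line, with $w$ of norm at most $3$, at both of which $\gamma$ is present. The systems $\Gamma=\Gamma(\lambda)$ and $\Gamma'=\Gamma(\lambda+w)$ are trivial and have different $W$. Group these $\lambda$ according to $(p,\Gamma,\Gamma',w,\gamma)$, with $\gamma$ taken modulo $\Z^3$, and choose a member $\lambda_1$ of each group.

Apply Lemma \ref{tree} to $\lambda_1$. By (P2) and (P3), $s=s_1u_1+s_2u_2$ with $|s_1|,|s_2|\le C$. Put
$$
q=s_2q_1-s_1q_2,\qquad b=s_2(b_1+\theta_1\lambda_1)-s_1(b_2+\theta_2\lambda_1).
$$
The first component of $b$ is $q$, and $q\cdot s=0$. Fix an integer $J>k$, depending only on the model, such that $b/J\in V_{\lambda_1}$. The proof of Lemma \ref{box}(iii), applied to one period of $\gamma$, shows that $\gamma$ is present at $\lambda_1+b/J$ and at $\lambda_1+w+b/J$. For each member $\lambda$ of the group put
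$$
\mu=J(\lambda+\lambda_1)+b .
$$
It is rational, with first component $p'=2Jp+q$. By convexity $\mu\in Z(\Gamma)$ and $\mu+2Jw\in Z(\Gamma')$. Between these two points the lifetime of $\gamma$ is longer than $J/k>1$. So every plane contains a translate of $\gamma$, and all essential curves of $\T_{p'}$ are parallel to it. By Lemma \ref{double}, the proof of Lemma \ref{transition} now goes through. It gives a marked parameter with first component $p'$ within distance $C$ of $\mu$.

Each marked parameter arises at most $C$ times. Indeed, it leaves at most $C$ possibilities for $w$ and for the order of all flips at $\mu$ and at $\mu+2Jw$. The bound (\ref{few}) applies to essential curves as well, so there are at most $C$ possibilities for $\Gamma,\Gamma',\gamma$. The relations $p\times p'=\pm s$ and $0<p_3<p_3'$ leave at most two for $p$. Within one group the points $\mu$ are at least $1$ apart.

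Finally, a short vector $n\in\Lambda_{p'}$ satisfies $|p\cdot n|\le C|n|$, because $p'$ is within $C$ of a multiple $tp$ with $t\ge1$. This confines $p$ to finitely many affine planes, which we discard from the count. So $\diam\T_{p'}\le CR/\rho$, and Claim A holds with $2JR$ in place of $R$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main1}, second part}]
Let $F$ be even. The fixed points of $\iota$ are critical points of $F$, so the tangencies of a nondegenerate triple come in distinct pairs $\pm s$. No switch is equivalent to its mirror image. Hence the model of Lemma \ref{model} can be chosen symmetric. With cosines and symmetric $\tau$, the map (\ref{subm}) is a submersion onto the symmetric heights. Claims D to G and the conclusion of Section 3 carry over, with Lemma \ref{symm} in place of Theorem \ref{main2} and $k/2$ in place of $k$. The auxiliary functions $F'$ in Claim G need not be even.

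It remains to check Lemma \ref{nondeg}. Let $\mathscr P$ consist of the even trigonometric polynomials of degree at most six in each variable. If $x\ne-x$ in $\T^3$, choose $j$ with $\sin2\pi x_j\ne0$ and put $E(z)=\sin2\pi x_j+\sin2\pi z_j$. For $P$ of degree at most two, $PE^4+(PE^4)\circ\iota$ lies in $\mathscr P$ and has the same $2$-jet at $x$ as $PE^4$. So the $2$-jets at $x$ are arbitrary, and $P=(1+tL)^2$ gives the nonnegative function needed in case (I). At the eight fixed points of $\iota$ the Hessians are arbitrary, and these points give eight more sections of type (II).

In case (II) take $G(z)=\gamma-d(z-x)d(z+x)$, and use balls around both $x$ and $-x$. The bad balls form at most two families, and within each they are more than $2D+4$ apart. So a path meets at most two bad balls, and the argument ends as before.
\end{proof}

\section{Final Remarks}

The following example shows why part (a) of Theorem \ref{main2} would not be enough.

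\begin{example}\label{example}
Let $F(x)=\cos2\pi x_1+\cos2\pi x_2+\cos2\pi x_3$.
\end{example}
\noindent
Translation by $(\frac12,\frac12,\frac12)$ changes $F$ into $-F$, so $c_-=-c_+$ for every $H$. Whenever $c_-=c_+$, the common value is therefore $0$. A statement about almost every level says nothing about these directions. In general the level $c_-=c_+$ is selected by the direction, and one has to work inside a hypersurface of the parameter space. This is what part (b) does.

Theorem \ref{main1} applies to almost every small perturbation of this $F$, even or not. If the $\varepsilon_j$ decrease fast enough, the perturbations are real analytic. It does not apply to $F$ itself, because the proof needs the heights of the saddles to vary independently of $H$.

The second part of Novikov's conjecture is not proved here. The estimate (\ref{density}) holds in every ball, but it gives no lower bound for the width of the cells that fill the ball. So it does not show that $\mathscr E(F)$ has Hausdorff dimension less than two.

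\begin{thebibliography}{99}

\bibitem{AHS} A. Avila, P. Hubert and A. Skripchenko, On the Hausdorff dimension of the Rauzy gasket, {\it Bull. Soc. Math. France} {\bf 144} (2016), 539--568.

\bibitem{BKW} R. J. Baxter, S. B. Kelland and F. Y. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, {\it J. Phys. A} {\bf 9} (1976), 397--406.

\bibitem{DL} R. De Leo, A survey on quasiperiodic topology, arXiv:1711.01716.

\bibitem{DD} R. De Leo and I. A. Dynnikov, Geometry of plane sections of the infinite regular skew polyhedron $\{4,6\,|\,4\}$, {\it Geom. Dedicata} {\bf 138} (2009), 51--67.

\bibitem{DSS} K. Drach, L. Staresinic and S. van Strien, Topological prevalence of finite type interval translation maps, arXiv:2605.00186.

\bibitem{D1} I. A. Dynnikov, Semiclassical motion of the electron. A proof of the Novikov conjecture in general position and counterexamples, {\it Amer. Math. Soc. Transl. Ser. 2} {\bf 179} (1997), 45--73.

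\bibitem{D2} I. A. Dynnikov, The geometry of stability regions in Novikov's problem on the semiclassical motion of an electron, {\it Russian Math. Surveys} {\bf 54} (1999), 21--59.

\bibitem{DS} I. Dynnikov and A. Skripchenko, Minimality of interval exchange transformations with restrictions, arXiv:1510.03707.

\bibitem{E} D. Eppstein, Dynamic generators of topologically embedded graphs, {\it Proc. 14th ACM--SIAM Symposium on Discrete Algorithms} (2003), 599--608.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, {\it Bull. Amer. Math. Soc.} {\bf 27} (1992), 217--238.

\bibitem{MN} A. Ya. Maltsev and S. P. Novikov, Dynamical systems, topology, and conductivity in normal metals, {\it J. Stat. Phys.} {\bf 115} (2004), 31--46.

\bibitem{NPR} A. Nogueira, B. Pires and R. A. Rosales, Asymptotically periodic piecewise contractions of the interval, arXiv:1310.5784.

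\bibitem{N} S. P. Novikov, The Hamiltonian formalism and a many-valued analogue of Morse theory, {\it Russian Math. Surveys} {\bf 37}:5 (1982), 1--56.

\bibitem{PR} O. Paris-Romaskevich, Tiling billiards and Dynnikov's helicoid, {\it Trans. Moscow Math. Soc.} {\bf 82} (2021).

\bibitem{Z} A. V. Zorich, A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field, {\it Russian Math. Surveys} {\bf 39}:5 (1984), 287--288.

\end{thebibliography}

\end{document}
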